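\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BM}{\mathbb{M}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
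\newcommand{\sT}{\mathsf{T}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Tan}{\mathrm{Tan}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\vir}{\mathrm{vir}}

\begin{document}

\title[The Beauville-Voisin conjecture for moduli of twisted sheaves]{Tautological classes and the Beauville-Voisin conjecture for moduli of twisted sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Maulik and Negu\c{t} proved that the small tautological classes on the Hilbert scheme of points of a K3 surface generate a subring of the Chow ring which injects into cohomology. We show that one may adjoin the Chern classes of the tangent bundle, and replace the Hilbert scheme by any smooth projective moduli space of stable sheaves, twisted or not, on any K3 surface. In particular, the Beauville-Voisin conjecture holds for every projective hyperk\"ahler variety of $K3^{[n]}$ type with Picard number at least four. No hypothesis on the motive of the surface is needed.
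\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
All varieties are complex, and Chow groups $A^*$ and cohomology groups $H^*$ have rational coefficients. Let $S$ be a projective K3 surface with a Brauer class, which may be trivial. By a \emph{moduli space} we mean the space $M = M(v)$ of Gieseker stable twisted sheaves on $S$, of dimension 1 or 2, with a Mukai vector $v$ for which there are no strictly semistable sheaves. It is smooth and projective.

Let $\CE$ be a (twisted) universal sheaf on $M \times S$, and let $R(S) \subset A^*(S)$ be the subring generated by divisors. Following \cite{MN}, the classes:
\begin{equation}
\label{eqn:small}
\pi_{M*} \Big[ \ch_k(\CE) \cdot \pi_S^*(\gamma) \Big] \in A^*(M), \qquad k \geq 0, \ \gamma \in R(S)
\end{equation}
are called small tautological classes. We prove the following.

\begin{theorem}
\label{thm:main}
For any moduli space $M$ on any twisted K3 surface, the cycle class map $A^*(M) \rightarrow H^*(M)$ is injective on the subring generated by the divisor classes, the small tautological classes and the Chern classes of $\Tan_M$.
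\end{theorem}

The main theorem of Maulik and Negu\c{t} \cite{MN} is this statement for $M = \Hilb_n(S)$, without the Chern classes. Those classes are required by the following conjecture of Beauville \cite{B} and Voisin \cite{V}.

\begin{conjecture}
\label{conj:bv}
If $X$ is a projective hyperk\"ahler variety, every polynomial relation between divisors and Chern classes of $X$ which holds in $H^*(X)$ holds in $A^*(X)$.
\end{conjecture}

\begin{corollary}
\label{cor:bv}
Conjecture \ref{conj:bv} holds for every projective variety $X$ of $K3^{[n]}$ type whose Markman-Mukai lattice contains a nonzero isotropic class of type $(1,1)$. This includes, for all $n \geq 2$:
\begin{itemize}
\item every $X$ of Picard number at least $4$;
\item every $X$ with a nonzero divisor class of Beauville-Bogomolov square $0$;
\item every smooth projective moduli space of Bridgeland stable objects on a twisted K3 surface.
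\end{itemize}
\end{corollary}

Let $b$ be the rank of the transcendental lattice of $S$. For $\Hilb_n(S)$, Conjecture \ref{conj:bv} was proved by Voisin \cite{V} for $n \leq 2b+4$, and Fu and Tian \cite{FT} raised the bound to $(b+1)(b+2)$. Yin \cite{Y} proved it for all $n$ if the motive of $S$ is finite-dimensional. The part of the conjecture which involves only divisors follows for Hilbert schemes from \cite{MN} (see also \cite{O1}), and was proved by Rie\ss{} \cite{R2} for varieties of $K3^{[n]}$ type with an isotropic divisor class. For general moduli spaces of sheaves, identities between tautological classes were conjectured in \cite{BFMS}, and multiplicative isomorphisms of Chow motives were obtained in \cite{MSY} under a Franchetta hypothesis.

\subsection{}
The proof also applies to products. Note that the subring in the next statement contains the diagonal of $M_i \times M_j$ whenever $M_i = M_j$.

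\begin{theorem}
\label{thm:products}
Let $M_1,\dots,M_s$ be moduli spaces on the same twisted K3 surface $S$, with universal sheaves $\CE_1,\dots,\CE_s$. Suppose that $4s \leq b$, or that the motive of $S$ is finite-dimensional. Then the cycle class map is injective on the subring of $A^*(M_1 \times \dots \times M_s)$ generated by the divisor classes, the small tautological classes of the factors, and the Chern classes of the relative complexes $\RHom(\CE_i,\CE_j)$ for all $1 \leq i,j \leq s$.
\end{theorem}

\subsection{}
The argument of \cite{MN} places the small tautological classes in an irreducible module for a Heisenberg-Virasoro algebra. It is shown there that any such module which is closed under multiplication by $\ch_2(\Tan)$ is so large that its injectivity is equivalent to the finite-dimensionality of $S$. We therefore study the subring itself, through its integrals against descendent classes. These are computed by the following form of Wick's formula, whose notation is explained in Subsection \ref{sub:gauss}.

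\begin{theorem}
\label{thm:wick}
Let $M = M(v)$ be a moduli space, with $\la v,v \ra = 2n-2$, and let $Y$ be a smooth projective variety. For every invariant polynomial $D$ in the descendents of classes in $A^*(Y \times S)$, we have:
\begin{equation}
\label{eqn:wick}
\int_M D = (-1)^n [q^n] \, \BE_0(D) \quad \in A^*(Y)
\end{equation}
where $\BE_0$ is the Gaussian functional \eqref{eqn:gauss} and $[q^n]$ denotes a coefficient.
\end{theorem}

The covariance of $\BE_0$ is a bilinear form on polynomials in one variable, and its derivative under translation has rank 2. Inserting Chern classes of $M$ changes the covariance but preserves this property. It follows that relations in our subring are detected by a four-dimensional space of transcendental cohomology classes. The underlying linear algebra is that of displacement rank, familiar from the inversion of Toeplitz matrices \cite{KKM}.

We prove Theorem \ref{thm:wick} for Hilbert schemes in Section \ref{sec:hilb}, using a recursion in the style of \cite{EGL} and Markman's monodromy theorem \cite{M2}. The residue identity that we use resembles Nekrasov's $qq$-character relation \cite{Ne}. In cohomology one could then pass to other moduli spaces by deformation, as in \cite{O2}, but this is not available for Chow groups. Instead, Section \ref{sec:pairs} changes the rank by wall-crossing for pairs. The master space is that of Thaddeus and Mochizuki \cite{T,Mo}, and the vanishing caused by a second cosection is a known feature of K3 surfaces (see for instance \cite{MPT}). Section \ref{sec:twist} changes the Brauer class, by viewing moduli spaces of one-dimensional twisted sheaves as Tate-Shafarevich twists (compare \cite{M3}).

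\subsection{}
We do not prove Conjecture \ref{conj:bv} for all varieties of $K3^{[n]}$ type. Those which remain have Picard number at most 3 and an anisotropic algebraic Mukai lattice, and they include the very general member of each polarized family. Nor do we prove the conjecture of \cite{MN} on big tautological classes, which by \cite{MN,Y} is equivalent to the finite-dimensionality of $S$.

\section{The Chow ring and moduli spaces of a K3 surface}

\subsection{}
Let $c \in A^2(S)$ be the Beauville-Voisin class, so that $R(S) = \BQ \oplus A^1(S) \oplus \BQ c$ and $\sqrt{\td(S)} = 1+c$ by \cite{BV}. For a smooth projective variety $Y$, write:
$$
K = A^*(Y), \qquad H_K = A^*(Y \times S)
$$
An integral sign denotes push-forward along the indicated factor, and pull-backs along projections are omitted. The projectors $c_1$, $\Delta - c_1 - c_2$ and $c_2$ on $S \times S$ (where $c_i$ is the pull-back of $c$ from the $i$-th factor) decompose any $\gamma \in H_K$ as:
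$$
\gamma = \gamma_{(0)} + \gamma_{(1)} + \gamma_{(2)} c, \qquad \gamma_{(0)}, \gamma_{(2)} \in K
$$
We write $H^2_K$ for the image of the middle projector. The relations of \cite{BV} on $S^2$ and $S^3$, recalled in \cite[Section 2]{MN}, give:
\begin{equation}
\label{eqn:bv}
c \cdot \gamma_{(1)} = 0, \qquad \gamma_{(1)} \cdot \gamma'_{(1)} = c \int_S \gamma_{(1)} \gamma'_{(1)}
\end{equation}
The Mukai pairing on $H_K$ is the $K$-valued form:
$$
\la \gamma, \gamma' \ra = \int_S \gamma_{(1)} \gamma'_{(1)} - \gamma_{(0)} \gamma'_{(2)} - \gamma_{(2)} \gamma'_{(0)}
$$
There is an orthogonal decomposition $H_K = (K \otimes R(S)) \oplus T_K$, where $T_K$ is the image of the transcendental projector $\Delta^\tr$. We may view $\Delta^\tr$ itself as an element $\delta \in T_{A^*(S)}$. Integration over the auxiliary copy of $S$ then gives:
\begin{equation}
\label{eqn:contract}
\int_S \la \gamma, \delta \ra \la \delta, \gamma' \ra = \la \gamma^\tr, \gamma'^\tr \ra, \qquad \int_S \la \delta, \delta \ra = b
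\end{equation}

\subsection{}
\label{sub:twisted}
Every Brauer class on $S$ is represented by a $\mu_N$-gerbe whose class in $H^2(S,\mu_N)$ is the reduction of an integral transcendental class. We fix such a gerbe. It is trivial on every curve $C \subset S$, because $H^2(C,\mu_N)$ is detected by the degrees on the components of $C$.

Twisted sheaves are sheaves of weight one on the gerbe. They have Chern characters in $A^*(S)$, and we regard the numerical class of $\ch(E)(1+c)$ as an element $v \in R(S)$, the Mukai vector of $E$. Stability is defined by the Hilbert polynomial $\chi(G,E(m))$, for a fixed ample class $h = c_1(\CO(1))$ and a fixed twisted vector bundle $G$. We refer to \cite{Yo,Ni} for the moduli spaces. If $M(v)$ is nonempty, its dimension is $2n = \la v,v \ra + 2$.

The universal sheaf exists over a finite gerbe on $M$, and $\ch(\CE) \in A^*(M \times S)$ is well defined up to a factor $e^l$ with $l \in A^1(M)$. We allow all such factors. Write:
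$$
\ch(\CE)(1+c) = \sum_{j \geq 0} \frac {\rho_j}{j!}
$$
where $(\rho_j)_{(0)}, (\rho_j)_{(2)} \in A^j(M)$ and $(\rho_j)_{(1)} \in A^{j+1}(M \times S)$. Thus $\rho_0 = v$. The \emph{descendents} of $\gamma \in H_K$ are the classes:
$$
p_j(\gamma) = \la \rho_j, \gamma \ra \in A^*(Y \times M)
$$
For $\gamma \in R(S)$, they span the same space as the classes \eqref{eqn:small}. Grothendieck-Riemann-Roch gives, for any two moduli spaces:
\begin{equation}
\label{eqn:grr}
\ch \, \RHom(\CE,\CE') = - \sum_{i,j \geq 0} \frac {(-1)^i}{i! j!} \la \rho_i, \rho'_j \ra
\end{equation}
The same formula holds if one of the families is a constant bundle $P$ whose class $w = \ch(P)(1+c) \in A^*(S)$ lies in $R(S)$. Such a family has $\rho_0 = w$ and $\rho_j = 0$ for $j>0$. Recall also that $\ch(\Tan_M) = 2 - \ch \, \RHom(\CE,\CE)$ on $M$.

\begin{proposition}
\label{prop:diagonal}
Let $X$ be a product of moduli spaces.

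(a) If $\omega \in A^*(X)$ satisfies $\int_X \omega D = 0$ for every $Y$ and every polynomial $D$ in the descendents of the factors, then $\omega = 0$.

(b) The group $A^1(X)$ is spanned by small tautological classes of the factors.
\end{proposition}

\begin{proof}
By Markman's formula \cite{M1}, the diagonal of $M \times M$ is $c_{2n}(-\RHom(\CE,\CE'))$, where $\CE$ and $\CE'$ come from the two factors. It holds in Chow and for twisted sheaves, see \cite{Bu} and \cite[Section 3]{FFZ}. By \eqref{eqn:grr}, the diagonal of $X$ is therefore a polynomial in descendents with $Y = X$. This proves (a).

The same formula shows that $H^*(M)$ is generated by the $p_j(\gamma)$ with $\gamma \in H^*(S)$. Hence $H^1(M) = 0$, and $p_1$ is a surjection from the Mukai Hodge structure $H^*(S)$ onto $H^2(M)$. Taking Hodge classes proves (b).
\end{proof}

\subsection{}
\label{sub:gauss}
Let $\BD_v$ be the commutative $K$-algebra generated by symbols $p(V)$, depending $K$-linearly on $V \in H_K[u]$, subject to $p(\gamma) = \la v, \gamma \ra$ for constant $\gamma$. We write $p_j(\gamma) = p(\gamma u^j)$, so that $\BD_v$ maps to $A^*(Y \times M)$. Multiplying $\ch(\CE)$ by $e^z$ corresponds to the homomorphism:
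$$
\sT_z : \BD_v \rightarrow \BD_v[z], \qquad p(V(u)) \mapsto p(V(u+z))
$$
We call $D$ \emph{invariant} if $\sT_z D = D$. Choose $\xi = p_1(\gamma)$ with $\gamma \in R(S)$ and $\la v,\gamma \ra = 1$. Then $\sT_z \xi = \xi + z$, so:
\begin{equation}
\label{eqn:tilde}
D \mapsto \widetilde{D} = (\sT_z D)|_{z = -\xi}
\end{equation}
is an algebra retraction onto the invariants, with kernel $(\xi)$. If $\ch(\CE)$ is normalized so that $\xi$ vanishes on $M$, then $D$ and $\widetilde{D}$ define the same class.

For a polynomial $V(u)$, define polynomials $V_j$ in $q$ and $z$ by:
\begin{equation}
\label{eqn:modes}
V(z + \tau + q \tau^{-1}) = V_0 + \sum_{j \geq 1} V_j \cdot (\tau^j + q^j \tau^{-j})
\end{equation}
Let $\BE_z : \BD_v \rightarrow K[q,z]$ be the $K$-linear map given, order by order in $V$, by:
\begin{equation}
\label{eqn:gauss}
\BE_z \big( e^{p(V)} \big) = \exp \Big( \la v, V_0 \ra - \frac 12 \sum_{j \geq 1} j q^j \la V_j, V_j \ra \Big)
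\end{equation}
In other words, $\BE_z$ evaluates a product of generators as a sum over all partial pairings of its factors. An unpaired factor $p(V)$ contributes $\la v, V_0 \ra$, and a pair $p(V), p(U)$ contributes $-\sum_j j q^j \la V_j,U_j \ra$. We have $\BE_z = \BE_0 \circ \sT_z$. We write $W_v(D)$ for the right-hand side of \eqref{eqn:wick}.

For example, $c_2(\Tan_M) = \la \rho_1,\rho_1 \ra - p_2(v)$ has mean $-(4n+20)q$ and variance $(52-4n)q^2$. So \eqref{eqn:wick} gives the familiar numbers $c_2 = 24$ for $n=1$ and $c_2^2 = 28^2+44 = 828$ for $n=2$.

\section{The proof of the main Theorem}

\subsection{}
In this Section we assume Theorem \ref{thm:wick}. Fix $s \geq 1$, and let $\CP = \BQ[u]^{\oplus s}$ with the operator $\partial = d/du$. It acts on the symmetric tensors $\Sym^2 \CP \subset \CP \otimes \CP$ by $\partial \otimes 1 + 1 \otimes \partial$. This action is surjective, because $\partial_u + \partial_{u'}$ is surjective on $\BQ[u,u']$, and it at most doubles the rank of a tensor.

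Let $B$ be a symmetric bilinear form on $\CP$ with values in a commutative $\BQ$-algebra $\Lambda$. We also regard $B$ as a linear function on $\Sym^2 \CP$. We call it \emph{special} if there are linear maps $\lambda_i,\mu_i : \CP \rightarrow \Lambda$ such that:
\begin{equation}
\label{eqn:special}
B(\partial f, g) + B(f, \partial g) = \sum_{i=1}^s \Big( \lambda_i(f) \mu_i(g) + \mu_i(f) \lambda_i(g) \Big)
\end{equation}

\begin{lemma}
\label{lem:special}
Let $B$ be the orthogonal sum of $s$ copies of the form $-\sum_{j \geq 1} j q^j f_j g_j$, with a separate pair of variables $q_i,z_i$ for each copy. Let $F = \sum_a t_a F_a$, where the $t_a$ are finitely many formal variables and the $F_a \in \Sym^2 \CP$ satisfy $\partial F_a = 0$. Then:
$$
B_F = B + BFB + BFBFB + \dots
$$
is a special form with values in $\Lambda = \BQ[q_1,z_1,\dots,q_s,z_s][[t]]$.
\end{lemma}

\begin{proof}
Write $f' = \partial f$. Applying $\tau \partial_\tau$ to \eqref{eqn:modes} gives $j f_j = f'_{j-1} - q f'_{j+1}$ for $j \geq 1$. Therefore the following sum telescopes:
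\begin{align*}
\sum_{j \geq 1} j q^j (f'_j g_j + f_j g'_j) &= \sum_{j \geq 1} q^j \Big( f'_j g'_{j-1} + f'_{j-1} g'_j - q f'_j g'_{j+1} - q f'_{j+1} g'_j \Big) \\
&= q (f'_1 g'_0 + f'_0 g'_1)
\end{align*}
So $B$ is special. Now view $B$ as a map from $\CP$ to its dual, and $F$ as a map in the opposite direction. Then $\partial F + F \partial^* = 0$ and $B_F = B(1-FB)^{-1} = (1-BF)^{-1}B$. Hence:
$$
\partial^* B_F + B_F \partial = (1-BF)^{-1} (\partial^* B + B \partial) (1-FB)^{-1}
$$
Thus $B_F$ satisfies \eqref{eqn:special}, with $\lambda_i$ and $\mu_i$ composed with $(1-FB)^{-1}$.
\end{proof}

\begin{lemma}
\label{lem:rank}
Let $B$ be a special form with values in $\Lambda$, let $\kappa : \Lambda \rightarrow \BQ$ be a linear map, and let $m \geq 0$. If the polynomial function $\Phi(\Xi) = \kappa(B(\Xi)^m)$ on $\Sym^2 \CP$ vanishes on all tensors of rank at most $4s$, then $\Phi = 0$.
\end{lemma}

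\begin{proof}
Since $\partial$ is surjective, it is enough to prove the vanishing of:
$$
\Psi(\Xi) = \Phi(\partial \Xi) = \kappa \Big[ \Big( 2 \sum_{i=1}^s \Xi(\lambda_i,\mu_i) \Big)^m \Big]
$$
Restrict $\Psi$ to the symmetric square of a finite-dimensional subspace of $\CP$, and choose a basis, so that $\Xi$ becomes a symmetric matrix. Let $L$ be the span of the functions $\Xi \mapsto \Tr(C\Xi)^m$, where $C$ is a rational symmetric matrix of rank at most $2s$.

The expression in square brackets lies in $L$ whenever $\lambda_i,\mu_i$ are rational vectors. So its coefficients, as a polynomial in the entries of these vectors, lie in $L$. Hence $\Psi \in L$, say $\Psi(\Xi) = \sum_k a_k \Tr(C_k \Xi)^m$. Each $\partial C_k$ has rank at most $4s$, so:
$$
0 = \sum_k a_k \Psi(C_k) = \Big\| \sum_k a_k C_k^{\otimes m} \Big\|^2
$$
for the Euclidean norm. It follows that $\Psi = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:products}]
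Let $X = M_1 \times \dots \times M_s$. On each factor, choose $\xi_i$ as in \eqref{eqn:tilde} and normalize $\ch(\CE_i)$ so that $\xi_i$ vanishes. This does not change the subring in question, since it contains all divisors. For $V \in H_K \otimes \CP$, let $p(V)$ be the sum of the corresponding descendents on the $s$ factors. For $F = \sum f \otimes g \in \Sym^2 \CP$, put:
$$
\{F\} = \int_S \sum p(\delta f) \, p(\delta g) \in A^*(X)
$$
By \eqref{eqn:contract} and \eqref{eqn:grr}, the class $\ch_k \RHom(\CE_i,\CE_j)$ is a polynomial in small tautological classes plus a multiple of $\{F\}$. Here $F$ is the symmetrization of $(u'-u)^k$, placed in the $(i,j)$ summand of $\CP \otimes \CP$, and so $\partial F = 0$. By Proposition \ref{prop:diagonal}(b), any element $\omega$ of our subring is therefore a polynomial in small tautological classes and in finitely many $\{F_a\}$ with $\partial F_a = 0$.

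We apply Theorem \ref{thm:wick} on all factors, writing $q,z,\xi,n$ for the corresponding $s$-tuples. Let $A$ be a polynomial in descendents of $R(S)$, and let $D$ be a polynomial in descendents of $T_K$. Since $R(S)$ is orthogonal to $T_K$, no pairing joins a factor of the first kind to a factor of the second kind. Hence:
\begin{equation}
\label{eqn:separate}
\int_X A D = \int_X \widetilde{A} \widetilde{D} = \kappa_A(\BE_z D)
\end{equation}
where $\kappa_A$ is the $K$-linear extension of the map $\BQ[q,z] \rightarrow \BQ$ given by:
$$
\kappa_A(f) = (-1)^{n_1+\dots+n_s} [q^n] \, \BE_0 \big( \widetilde{A} \cdot f(q,-\xi) \big)
$$

Let $V \in T_K \otimes \CP$, and let $\Xi_V = \la V,V \ra \in K \otimes \Sym^2 \CP$ be its Gram tensor. Put $F = \sum t_a F_a$. We apply \eqref{eqn:separate} to the terms of $e^{\{F\}/2 + p(V)}$, using one auxiliary copy of $S$ for each factor $\{F\}$. There are no unpaired factors, because $v$ is orthogonal to $T_K$. A complete pairing splits into chains which join two factors $p(V)$, and closed loops. By \eqref{eqn:contract}, the chains add up to $B_F(\Xi_V)$, and a loop of length $k$ gives $b \, \Tr((FB)^k)$. Therefore:
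$$
\int_X A \, e^{\{F\}/2 + p(V)} = \kappa_A \left[ \exp \Big( \frac b2 \sum_{k \geq 1} \frac {\Tr((FB)^k)}k + \frac 12 B_F(\Xi_V) \Big) \right]
$$
Taking coefficients in $t$ and linear combinations, we obtain a linear map $\kappa : \Lambda \rightarrow \BQ$, independent of $Y$ and $V$, such that:
\begin{equation}
\label{eqn:omega}
\int_X \omega \, e^{p(V)} = \sum_{m \geq 0} \frac {\Phi_m(\Xi_V)}{2^m m!}, \qquad \Phi_m(\Xi) = \kappa \big( B_F(\Xi)^m \big)
\end{equation}

Suppose that $\omega$ is homologically trivial. We claim that \eqref{eqn:omega} vanishes. By polarization, \eqref{eqn:omega} is equivalent to a formula for each of the classes:
\begin{equation}
\label{eqn:universal}
\int_X \omega \, p(\delta_1 f_1) \dots p(\delta_k f_k) \in A^*(S^k), \qquad f_1,\dots,f_k \in \CP
\end{equation}
as a polynomial in the $\Delta^\tr_{ij}$, where $\delta_i$ is the class $\delta$ on the $i$-th factor of $Y = S^k$. These classes are homologically trivial. If the motive of $S$ is finite-dimensional, they vanish by Yin's theorem \cite{Y} that divisors and diagonals then generate a subring of $A^*(S^k)$ which injects into cohomology.

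Assume instead that $4s \leq b$. Pair the cohomology classes of \eqref{eqn:universal} with vectors in $H^2_\tr(S,\BC)$. We find that $\Phi_m$ vanishes on the Gram tensor of every element of $H^2_\tr(S,\BC) \otimes \CP$, that is, on every symmetric tensor of rank at most $b$. Lemmas \ref{lem:special} and \ref{lem:rank} imply that $\Phi_m = 0$, which proves the claim.

The claim also applies to $\omega A$, for any polynomial $A$ in small tautological classes. Hence $\int_X \omega D = 0$ for every polynomial $D$ in descendents, and $\omega = 0$ by Proposition \ref{prop:diagonal}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $b \leq 3$, then $S$ has Picard number 19 or 20, and its motive is finite-dimensional by Pedrini \cite{Pe}. So Theorem \ref{thm:products} always applies with $s=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bv}]
By Huybrechts' twisted version \cite[Section 4]{H} of Addington's criterion \cite{A}, the hypothesis implies that $X$ is birational to a moduli space $M$ of stable twisted sheaves (see also \cite{Pr}). By Rie\ss{} \cite{R1}, there is a correspondence which induces graded ring isomorphisms $A^*(X) \cong A^*(M)$ and $H^*(X) \cong H^*(M)$, and which preserves Chern classes. The assertion now follows from Theorem \ref{thm:main}.

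If $X$ has Picard number at least 4, the $(1,1)$ part of its Markman-Mukai lattice is indefinite of rank at least 5, hence isotropic by Meyer's theorem. In the other two cases, the isotropic class is the given divisor, or the Mukai vector of a point.
\end{proof}

\section{Wick's formula for Hilbert schemes}
\label{sec:hilb}

\subsection{}
Let $v = v'+w$ in $R(S)$, and suppose that:
$$
\la v,v \ra = 2n-2, \qquad \la v',v' \ra = 2n'-2, \qquad \la w,w \ra = 2k-2
$$
for integers $n,n'$ and $k \geq 0$. Note that:
\begin{equation}
\label{eqn:numerics}
n' = n - \la v,w \ra + k - 1, \qquad n = n' + \la v',w \ra + k - 1
\end{equation}
Adjoin to $K$ a variable $\e$ with $\e^2 = 0$, and let $\eta \in \e H_K$ be orthogonal to $v$ and $w$. We require $\eta = 0$ if $k=0$. Define an isomorphism:
$$
\iota : \BD_v \rightarrow \BD_{v'}, \qquad p(V) \mapsto p(V) + \la w, V(0) \ra + \la \eta, V'(0) \ra
$$
In either algebra, consider the Laurent series in $z^{-1}$:
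$$
\sY(z) = z^{p_0(w)} \exp p \Big( w \log \Big( 1 + \frac uz \Big) - \frac {\eta}{z+u} \Big)
$$
For $D \in \BD_v$, put:
$$
\sR(D) = [z^{-1}] \, \sY(z) \, \sT_z D, \qquad \sR'(D) = (-1)^{\la v',w \ra - 1} [z^{-1}] \, \sY(z)^{-1} \, \sT_z \iota D
$$
These are invariant elements of $\BD_v$ and $\BD_{v'}$, because a residue at infinity is unchanged by translation. If $D$ is invariant and $e = -\la v,w \ra > 0$, then $\sR(D\xi^{e-1}) = D$. The same reasoning applies to $\sR'$, and we conclude that:
\begin{equation}
\label{eqn:onto}
\begin{aligned}
&\sR \text{ maps onto the invariants of } \BD_v \text{ if } \la v,w \ra < 0, \\
&\sR' \text{ maps onto the invariants of } \BD_{v'} \text{ if } \la v',w \ra > 0.
\end{aligned}
\end{equation}

\begin{lemma}
\label{lem:reflection}
We have $W_v(\sR D) = W_{v'}(\sR' D)$ for all $D \in \BD_v$.
\end{lemma}

\begin{proof}
Take $D = e^{p(V)}$, order by order in $V$. Write $z = x+y$ and $q = xy$, where $x = z - q/z - \dots$. For any $f \in K[q]((z^{-1}))$ we have:
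\begin{equation}
\label{eqn:change}
[z^{-1} q^n] \, f = [x^n y^n] \, (x-y) f
\end{equation}
where the right-hand side is expanded in $y/x$. Indeed, by homogeneity it is enough to take $f = z^{2l-1}q^{n-l}$. The coefficient of $t^l$ in $(1-t)(1+t)^{2l-1}$ is 1 for $l=0$ and 0 otherwise, as required.

Since $z + \tau + q/\tau = x(1+\tau/x)(1+y/\tau)$, the coefficients \eqref{eqn:modes} of the logarithm are $\log x$ for $j=0$ and $-(-x)^{-j}/j$ for $j \geq 1$. Those of its derivative are obtained by applying $\partial_z$, and $\partial_z y = -y/(x-y)$. Therefore \eqref{eqn:gauss} gives:
$$
\BE_0 \big( \sY(z) \, \sT_z D \big) = x^{\la v,w \ra} (1-y/x)^{k-1} e^{\Omega + \Theta(x,y)}
$$
Here $\Omega$ is the exponent in \eqref{eqn:gauss}, which is symmetric in $x$ and $y$, and:
$$
\Theta(x,y) = \sum_{j \geq 1} (-y)^j \Big\la V_j, w + \frac {j\eta}{x-y} \Big\ra
$$
By \eqref{eqn:numerics} and \eqref{eqn:change}, we obtain:
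\begin{equation}
\label{eqn:left}
W_v(\sR D) = (-1)^n [x^{n'} y^n] \, (x-y)^k e^{\Omega + \Theta(x,y)}
\end{equation}

The same computation for $\sR'$ produces the exponent:
$$
\Omega - \la w,V_0 \ra - \Theta(x,y) + \la w, V(0) \ra + \la \eta, V'(0) \ra
$$
This equals $\Omega + \Theta(y,x)$, as one sees by evaluating \eqref{eqn:modes} and its $\tau$-derivative at $\tau = -y$. Hence:
\begin{equation}
\label{eqn:right}
W_{v'}(\sR' D) = (-1)^{n-k} [x^n y^{n'}] \, (x-y)^k e^{\Omega + \Theta(y,x)}
\end{equation}
By our assumptions on $k$ and $\eta$, the expression $(x-y)^k e^{\Omega+\Theta}$ is a polynomial in $x,y$ at each order in $V$. We may therefore exchange $x$ and $y$, which turns \eqref{eqn:right} into \eqref{eqn:left}.
\end{proof}

\begin{proposition}
\label{prop:hilb}
Theorem \ref{thm:wick} holds for sheaves of rank one.
\end{proposition}

\begin{proof}
Tensoring with a (twisted) line bundle replaces each $\rho_j$ by $e^l \rho_j$ for some $l \in A^1(S)$, and multiplication by $e^l$ is an isometry, by \eqref{eqn:bv}. So we may assume that $M = \Hilb_n$, $v = 1+(1-n)c$, and $\CE$ is the universal ideal sheaf $\CI_n$. We use induction on $n$, the case $n=0$ being trivial.

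\emph{Step 1.} Let $w = -c$ and $\eta = -\e \gamma$ with $\gamma \in H^2_K$. We claim that:
\begin{equation}
\label{eqn:recursion}
\int_{\Hilb_n} \sR D = \int_{\Hilb_{n-1}} \sR' D
\end{equation}
Let $Z$ be the smooth nested Hilbert scheme of ideals $I_n \subset I_{n-1}$. It carries the support map to $S$ and the line bundle $\CL$ with fibers $I_{n-1}/I_n$. Put $z = -c_1(\CL)$. By \cite[Section 6]{MN}, the push-forwards of $z^j$ to $\Hilb_n \times S$ and $\Hilb_{n-1} \times S$ are $c_{j+2}(\CI_n)$ and $c_j(-\CI_{n-1})$, respectively. In the $K$-theory of $Z \times S$ we have:
\begin{equation}
\label{eqn:nested}
\CI_n \otimes \CL^{-1} = \CI_{n-1} \otimes \CL^{-1} - \CO_\Delta
\end{equation}
Evaluate $D$ on this class, multiply by the pull-back of $c + \e\gamma$ under the support map, and integrate over $Z$.

By \eqref{eqn:bv}, the map $\varphi(\alpha) = \int_S \alpha \cdot (c+\e\gamma) = \alpha_{(0)} + \e \la \alpha,\gamma \ra$ is a ring homomorphism. It sends $j! \, \ch_j(\CI)$ to $p_j(w) + \e j p_{j-1}(\gamma)$, and therefore it sends $\sum_j c_j(\CI) z^{1-j}$ to $\sY(z)$. So computing our integral with the left-hand side of \eqref{eqn:nested} gives $\int \sR D$.

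The family $-\CO_\Delta$ over $S$ has $\rho_0 = w$, $\rho_1 = -(\Delta - c_1 - c_2)$ and $\rho_2 = -2c_1(1-c_2)$. Since $\varphi(c) = 0$, the map $\varphi$ sends its descendent $p(V)$ to $\la w,V(0) \ra + \la \eta,V'(0) \ra$. So the right-hand side of \eqref{eqn:nested} gives $\int \sR' D$, and \eqref{eqn:recursion} follows.

\emph{Step 2.} Let $J$ be the difference of the two sides of \eqref{eqn:wick}, viewed as a linear functional on invariants. By \eqref{eqn:recursion}, Lemma \ref{lem:reflection} and the induction hypothesis, $J \circ \sR = 0$. Take $\xi = p_1(w)$. For invariant $D$ and $j \geq 0$, we have $\sR(D\xi^j) = D \cdot [z^{-j-1}] \, \sY(z-\xi)$, and:
$$
\sY(z-\xi) = z \exp \Big( \sum_{j \geq 2} \frac {(-1)^j \widetilde{p}_j(c)}{j z^j} \Big) \Big( 1 + \e \sum_{j \geq 1} \frac {(-1)^j \widetilde{p}_j(\gamma)}{z^{j+1}} \Big)
$$
Consider the coefficients of negative powers of $z$, first modulo $\e$ and then at order $\e$. As $\gamma$ varies, they generate the ideal:
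$$
\fa = \big( \widetilde{p}_j(\gamma') \ : \ j \geq 1, \ \gamma' \in H^2_K \oplus Kc \big)
$$
of the invariant algebra. Hence $J(\fa) = 0$. It remains to evaluate $J$ on monomials in the $\widetilde{p}_j(v)$. These values are rational numbers, which may be computed in cohomology.

\emph{Step 3.} For $n=1$ we have $v=1$, and the monomials of degree 2 are $p_1(1)^2$ and $p_2(1) + 2p_1(c)p_1(1)$. Both sides of \eqref{eqn:wick} give $0$ on the first and $-2$ on the second.

For $n \geq 2$, replace $H_K$ by $H = H^*(S,\BC)$. Taking cycle classes in the universal case $Y = S^m$ shows that $J(\fa) = 0$ still holds. Markman's theorem (\cite{M2}, see \cite[Section 2]{O2}) associates to every isometry $g$ of $H$ fixing $v$ a ring automorphism of $H^*(M,\BC)$. It preserves $\int_M$ and sends $p_j(\gamma)$ to $p_j(g\gamma)$, in the normalization $p_1(v) = 0$. Since $W_v$ is also preserved by $g$, the functional $J$ vanishes on the homogeneous ideal $\sum_g g\fa$.

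The indecomposable elements of the invariant algebra form a copy of $v^\perp$ in degree 1, and a copy of $H$ in each higher degree. The image of $\fa$ in these spaces contains $H^2(S,\BC)$ and $H^2(S,\BC) \oplus \BC c$, respectively. The translates of these subspaces span everything, because $v^\perp$ is irreducible and $c \notin v^\perp$. Hence $\sum_g g\fa$ contains all invariants of positive degree. As $J(1) = 0$, we conclude that $J = 0$.
\end{proof}

\section{The geometry of pairs}
\label{sec:pairs}

\subsection{}
Fix a twisted vector bundle $P$, and the Mukai vector $v$ of sheaves of dimension $d$. Throughout this Section we assume one of the following:
\begin{equation}
\label{eqn:assume}
\begin{aligned}
&d = 1, \quad \text{or} \\
&d = 2, \ P \text{ is simple}, \ \mathrm{rk}(P) = \mathrm{rk}(v) \text{ and } \mu_{\max}(P) < \mu(v).
\end{aligned}
\end{equation}
A \emph{pair} is a pure twisted sheaf $E$ with Mukai vector $v$, together with a nonzero map $\phi : P \rightarrow E$. Let $E_\phi$ be the largest pure $d$-dimensional quotient of $\mathrm{Coker} \, \phi$. Write $\fp$ for the reduced Hilbert polynomial, and $\fp_{\max}$, $\fp_{\min}$ for its extreme values on the Harder-Narasimhan factors. Let $\theta > \fp(v)$ be a rational polynomial with the same leading term as $\fp(v)$. A pair is $\theta$-\emph{semistable} if:
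\begin{equation}
\label{eqn:semistable}
\fp_{\max}(E) \leq \theta \leq \fp_{\min}(E_\phi)
\end{equation}
where the second condition is empty if $E_\phi = 0$. This is the usual stability of pairs, with parameter a positive multiple of $\theta - \fp(v)$.

We use the GIT construction of \cite{Wa}, extended to projective Deligne-Mumford stacks in \cite{Lin}. It presents the stack of $\theta$-semistable pairs as $[U/GL_\nu]$, where $U$ has a projective good quotient. Here $U$ parametrizes pairs together with a basis of $\Hom(G,E(m))$, for a fixed $m \gg 0$.

Call $\theta$ a \emph{wall} if some $\theta$-semistable pair has an equality in \eqref{eqn:semistable}. In that case, splitting off the relevant Harder-Narasimhan factor gives a $\theta$-semistable pair with $\fp_{\max} = \theta$. For any semistable pair, the last Harder-Narasimhan factor of $E$ receives a nonzero map from $P$, so its slope is bounded below independently of $\theta$. Thus all the sheaves $E$ which occur form a bounded family \cite{Ni}, and there are finitely many walls.

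Off the walls, pairs form a projective fine moduli space $Z_\theta$, which only depends on the chamber. In the first chamber, the condition is that $E$ be semistable, provided that there are no strictly semistable sheaves of class $v$. In the last chamber, the condition is $E_\phi = 0$.

\subsection{}
Every semistable pair satisfies $\Ext^2(P,E) = 0$. This is clear if $d=1$. If $d=2$, Serre duality reduces it to showing that any map $\psi : E \rightarrow P$ is zero. The composition $\psi \phi$ is a scalar. This scalar is zero, as otherwise $E \cong P$. So the image of $\psi$ is a quotient of $E_\phi$. If it were nonzero, its slope would be at least $\mu(v) > \mu_{\max}(P)$, which is impossible.

The derived stack of twisted sheaves on $S$ is quasi-smooth, with tangent complex $\RHom(E,E)[1]$ (see \cite{TV}). Semistable pairs form an open substack in the total space of $\RHom(P,E)$, over the locus where this complex has amplitude $[0,1]$. So they also form a quasi-smooth stack, with:
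\begin{equation}
\label{eqn:tvir}
T^\vir = \RHom(P,E) - \RHom(E,E)
\end{equation}
Its obstruction sheaf surjects onto $\Ext^2(E,E)$, and the trace gives a surjective cosection $\sigma$. Any Deligne-Mumford stack $Z$ which is smooth over it inherits a perfect obstruction theory with such a cosection.

By Kiem-Li \cite{KL}, the virtual normal cone is supported in the kernel of any surjective cosection. Intersecting it with the zero section of the kernel of $\sigma$ defines the reduced class $[Z]^\red$. We need three of its properties.

\begin{enumerate}
\item If there is a second cosection $\sigma'$ such that $(\sigma,\sigma')$ surjects onto $\CO^2$, then $[Z]^\red = 0$. Indeed, the cone then lies in a subbundle of $\mathrm{Ker} \, \sigma$ with trivial quotient.

\item If $Z$ is a projective scheme, then $[Z]^\red$ is the component of dimension $\mathrm{rk} \, T^\vir + 1$ in $c(-T^\vir) \cap c_F(Z)$, where $c_F$ is Fulton's canonical class. This is Siebert's formula \cite{Si}. Its proof applies because removing a trivial quotient changes neither the Chern class of the ambient bundle nor the Segre class of the cone.

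\item Torus localization holds for reduced classes if $\sigma$ is invariant. Indeed, $[Z]^\red$ is up to sign the class of $Z \times \mathrm{Spec} \, \BC[t]$ localized by the cosection $t\sigma$, so \cite{CKL} applies.
\end{enumerate}

\begin{proposition}
\label{prop:wall}
Let $\Pi$ be a polynomial in the Chern classes of the $k$ pull-backs of the universal sheaf to $Z_\theta \times S^k$. Then $\int_{[Z_\theta]^\red} \Pi \in A^*(S^k)$ is the same in all chambers.
\end{proposition}

\begin{proof}
Let $\theta$ be a wall, with stack $[U/GL_\nu]$. All GIT below is relative to the projective good quotient of $U$.

A one-parameter subgroup with a limit in $U$ corresponds to a weighted filtration of $E$ whose graded pair is $\theta$-semistable, with $\phi$ in weight zero. The graded pieces of nonzero weight have reduced Hilbert polynomial $\theta$. Weights of one sign can occur exactly when the first inequality in \eqref{eqn:semistable} is an equality, and weights of the other sign exactly when the second one is. In either case a two-step filtration suffices. By the Hilbert-Mumford criterion, the semistable loci $U_\pm$ for the characters $\det^{\pm 1}$ are the loci where one or the other inequality is strict, and they consist of stable points. Their quotients are the moduli spaces $Z_\pm$ in the two adjacent chambers.

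Let $\Fl$ be the variety of full flags in $\BC^\nu$. Choose an ample equivariant line bundle $\CA$ on $\Fl$, with weights $a_1,\dots,a_\nu$ whose averages over any two disjoint nonempty sets of indices are different. For $t \gg 0$, the semistable locus of $\CA \otimes \det^{\pm t}$ on $U \times \Fl$ is $U_\pm \times \Fl$. Define:
$$
\BM = \big[ (U \times \Fl \times \BP(\BC \oplus \det))^{ss} / GL_\nu \big]
$$
using $\CA \boxtimes \CO(2t)$, linearized so that it restricts to $\CA \otimes \det^{\pm t}$ at the two poles of the projective line.

We claim that all semistable points are stable. Otherwise, some semistable point is fixed by a nontrivial one-parameter subgroup. This point does not lie over a pole, so the subgroup has determinant one, and therefore it has at least two nonzero weights on $E$. The image of the point in $U \times \Fl$ is semistable for $\CA \otimes \det^{t'}$, for some rational $t'$. Scaling either of the two weight spaces separately fixes both the pair and the flag, so it must act trivially on the fiber of this line bundle. This gives $\sum_{i \in I} (a_i + t') = 0$ for two disjoint nonempty sets $I$, contrary to the choice of $\CA$.

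Thus $\BM$ is a proper Deligne-Mumford quotient stack with the resolution property, smooth over $[U/GL_\nu]$. The group $\BC^*$ acts on it by scaling the projective line, and $\sigma$ is invariant. The fixed loci over the poles are full flag bundles over $Z_\pm$, whose virtual normal bundles are line bundles of opposite weights $\pm 1$.

On any other fixed component, a finite cover of $\BC^*$ acts on $E$, fixing $\phi$ and having nontrivial determinant. So $E = E' \oplus E''$, where $E' \neq 0$ is the part of weight zero and $E'' \neq 0$ is the rest. The fixed part of the obstruction sheaf surjects onto $\CO^2$ by the traces on $E'$ and $E''$. By property (1), the reduced class of such a component is zero.

Now integrate $\Pi \cdot e(\Tan_\Fl)$ over $[\BM]^\red$ equivariantly. The result is a polynomial in the equivariant parameter $\hbar$, with coefficients in $A^*(S^k)$. By property (3), its coefficient of $\hbar^{-1}$, which is zero, equals:
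$$
\pm \, \nu! \Big( \int_{[Z_+]^\red} \Pi - \int_{[Z_-]^\red} \Pi \Big)
$$
This proves the Proposition.
\end{proof}

\begin{proposition}
\label{prop:compare}
Assume \eqref{eqn:assume} with $d=2$, and suppose that the class $w = \ch(P)(1+c)$ lies in $R(S) \subset A^*(S)$. Let $v' = v-w$, which has rank zero. Suppose that $M(v)$ and $M(v')$ are moduli spaces, possibly for different choices of $G$. Then, with $\eta = 0$:
$$
\int_{M(v)} \sR D = \int_{M(v')} \sR' D \qquad \text{for all } D \in \BD_v
$$
\end{proposition}

\begin{proof}
We evaluate $D$ on the universal sheaf of pairs and integrate over $[Z_\theta]^\red$. By Proposition \ref{prop:wall}, the answer does not depend on the chamber.

Represent $\RHom(P,\CE)$ on $M(v)$ by a complex $\CK^0 \rightarrow \CK^1$ of (twisted) vector bundles. In the first chamber, $Z_\theta$ is the zero locus of a section of $\CK^1(1)$ on the bundle $\BP(\CK^0)$ of lines, and its universal sheaf is $\CE \otimes \CO_{\BP(\CK^0)}(1)$. The virtual tangent bundle of this zero locus is \eqref{eqn:tvir} plus $\CO$. By property (2), the reduced class therefore pushes forward to $e(\CK^1(1))$. With $z$ the hyperplane class, the projection to $M(v)$ sends $f(z) \, e(\CK^1(1))$ to:
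\begin{equation}
\label{eqn:segre}
[z^{-1}] \, f(z) \sum_j c_j(\CK^1 - \CK^0) \, z^{\mathrm{rk}(\CK^1 - \CK^0) - j}
\end{equation}
By \eqref{eqn:grr}, the sum is $\sY(z)$. Hence our integral equals $\int_{M(v)} \sR D$.

In the last chamber, a pair is an extension $0 \rightarrow P \rightarrow E \rightarrow Q \rightarrow 0$ with $E$ torsion-free and $Q$ one-dimensional. The sheaf $Q$ is pure, since a zero-dimensional subsheaf would lift to $E$. Put $F = \mathcal{E}xt^1(Q,\CO) = Q^\vee[1]$, which is pure and twisted by the opposite class. An extension of $Q$ by $P$ is the same as a map $P^\vee \rightarrow F$. Its cokernel is $\mathcal{E}xt^1(E,\CO)$, which is zero-dimensional exactly when $E$ is torsion-free.

This duality holds in flat families. It identifies the last chamber for pairs $P \rightarrow E$ with the last chamber for pairs $P^\vee \rightarrow F$. On both sides \eqref{eqn:tvir} equals $-\RHom(Q,E)$, so the reduced classes agree by property (2). The integrand becomes $\iota D$ evaluated on $Q$.

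Finally, move the pairs $P^\vee \rightarrow F$ to their first chamber, using Proposition \ref{prop:wall} with $d=1$. Duality identifies the moduli space of $G^\vee$-stable sheaves $F$ with $M(v')$. If $\CE'$ is the universal sheaf of $M(v')$, the complex $\CK^\bullet$ is now $\RHom(\CE',P)[1]$, and $Q = \CE' \otimes \CO_{\BP(\CK^0)}(-1)$. So in \eqref{eqn:segre} we have $f(z) = \sT_{-z} \iota D$, and the sum is $(-1)^{\la v',w \ra} \sY(-z)^{-1}$. Replacing $z$ by $-z$ gives $\sR' D$.
\end{proof}

\begin{corollary}
\label{cor:torsion}
Theorem \ref{thm:wick} holds for untwisted one-dimensional sheaves.
\end{corollary}

\begin{proof}
Let $v' = \beta + \chi c$ with $\beta \cdot h > 0$. Take $P = \CO(m)$ with $m \gg 0$, so that $\la v',w \ra = m \beta \cdot h - \chi > 0$. Then $v = v'+w$ has rank one and satisfies \eqref{eqn:assume}. Proposition \ref{prop:compare}, Proposition \ref{prop:hilb} and Lemma \ref{lem:reflection} give:
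$$
\int_{M(v')} \sR' D = \int_{M(v)} \sR D = W_v(\sR D) = W_{v'}(\sR' D)
$$
and we conclude by \eqref{eqn:onto}.
\end{proof}

\section{The geometry of twisted sheaves}
\label{sec:twist}

\subsection{}
A trivialization of our gerbe on a curve $C \subset S$ is a twisted line bundle $L$ on $C$ with an isomorphism $L^N \cong \CO_C$. Such an $L$ always exists, by Subsection \ref{sub:twisted}. If $F$ is a sheaf on $C$, then $F$ and $F \otimes L$ are \'etale locally isomorphic on $S$, by isomorphisms which are canonical up to $N$-th roots of unity.

Consider a Schur functor of degree $j$ divisible by $N$, derived on $S$. The roots of unity act trivially on it, so its cohomology sheaves for $F$ and for $F \otimes L$ are canonically isomorphic. The same holds in families. The Adams operation $\psi^j$ is the alternating sum of the hook Schur functors of degree $j$, and it multiplies $\ch_k$ by $j^k$. In particular, $F$ and $F \otimes L$ have the same Mukai vector, and so one-dimensional twisted sheaves have integral Mukai vectors.

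\begin{proposition}
\label{prop:twist}
Theorem \ref{thm:wick} holds for twisted one-dimensional sheaves.
\end{proposition}

\begin{proof}
Let $M'$ be the twisted moduli space, with Mukai vector $\beta + \chi c$. Stability in dimension one depends on $G$ only through $c_1(G)/\mathrm{rk}(G)$. Let $M$ be the untwisted moduli space with the same Mukai vector and the same value of this ratio. Both spaces map to $|\beta|$ by the Fitting support, and tensoring with $L$ identifies their fibers over $C$. In particular $M$ has no strictly semistable sheaves. By Corollary \ref{cor:torsion}, it is enough to show that the classes:
\begin{equation}
\label{eqn:classes}
\int \ch_{k_1}(\CE_1) \dots \ch_{k_m}(\CE_m) \in A^*(S^m)
\end{equation}
agree for $M$ and $M'$ in a suitable normalization. Here $\CE_i$ is the universal sheaf on the $i$-th copy of $S$.

Let $\pi$ be the universal curve over $|\beta|$, and let $\Gamma = R^1\pi_*\mu_N$. By proper base change, the isomorphism classes of trivializations of the gerbe along $\pi$ form a $\Gamma$-torsor. These constructible sheaves are represented by algebraic spaces which are \'etale and of finite type over $|\beta|$. Tensoring with their sections defines an \'etale groupoid on $M \sqcup M'$, with quotient:
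$$
\CN = [M/\Gamma] = [M'/\Gamma]
$$
This is a smooth quasi-separated Deligne-Mumford stack of finite type, which need not be separated.

On the moduli stacks of $M$ and $M'$, let $\lambda$ be the determinant of cohomology of $(\psi^N \CE)(l)$. Scalar automorphisms act on it with weight $e = N(N^2\chi + Nl \beta \cdot h)$, and we choose $l$ so that $e>0$. Let $j>0$ be divisible by $e$. The cohomology sheaves which make up $\psi^j \CE \otimes \lambda^{-j/e}$ have weight zero, so they descend to $M \times S$ and $M' \times S$. By the canonical isomorphisms above, they descend further to $\CN \times S$.

Normalize $\ch(\CE)$ by $c_1(\lambda) = 0$. Taking derived tensor products, we see that for all positive $j_1,\dots,j_m$ divisible by $e$, the classes:
\begin{equation}
\label{eqn:adams}
\prod_{i=1}^m \Big( \sum_k j_i^k \, \ch_k(\CE_i) \Big)
\end{equation}
on $M \times S^m$ and $M' \times S^m$ are the Chern characters of the pull-backs of a single integral combination of coherent sheaves on $\CN \times S^m$.

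For any coherent sheaf $\CG$ on $\CN \times S^m$, we claim that there is a $\BQ$-cycle on this stack whose pull-backs to $M \times S^m$ and $M' \times S^m$ represent the Chern characters of the pull-backs of $\CG$. By d\'evissage, flattening and functorial resolution of singularities, we may replace $\CG$ by $Rf_*\CV$. Here $f : \CZ \rightarrow \CN \times S^m$ is projective, $\CZ$ is smooth, and $\CV$ is a vector bundle. Grothendieck-Riemann-Roch, applied after pulling back to the two projective varieties, reduces us to representing $f_*(\ch(\CV) \, \td(T_f))$ by a cycle. Using flag bundles, it is enough to intersect cycles with first Chern classes of line bundles. This is possible because the stabilizers are finite, so that some power of any line bundle on an integral closed substack has a nonzero rational section. The claim follows.

Now take an integral closed substack of $\CN \times S^m$. Its preimages in $M \times S^m$ and $M' \times S^m$ are reduced and of the same pure dimension. Their fibers over any point of $S^m$ are in bijection, as one sees by choosing one $L$ for each curve in $|\beta|$. So their push-forwards to $S^m$ are equal as cycles. Hence \eqref{eqn:adams} has the same push-forward from $M \times S^m$ and from $M' \times S^m$. Varying $j_1,\dots,j_m$ gives the equality of the classes \eqref{eqn:classes}.
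\end{proof}

\subsection{}
To return to positive rank, we need a suitable bundle $P$. Stable twisted bundles with Chern classes in $R(S)$ were found by Li and Li \cite{LL}. Since we need a prescribed rank but only simplicity, we give a direct construction.

\begin{lemma}
\label{lem:bundle}
Let $v$ be the Mukai vector of a torsion-free twisted sheaf $E$ of rank $r \geq 2$. There is a twisted bundle $P$ satisfying \eqref{eqn:assume} such that $w = \ch(P)(1+c)$ lies in $R(S)$, $\la v,w \ra < 0$, and $v - w = \beta + \chi c$ with $\beta \cdot h$ and $\chi$ coprime integers.
\end{lemma}

\begin{proof}
Let $P_0 = E^{\vee\vee}$. The integral Chow group of zero-cycles of degree zero is divisible, so $\ch(P_0)$ is congruent modulo $R(S)$ to an integral zero-cycle $\zeta$. Let $o$ be a point of class $c$. Choose a smooth connected curve $C$ through $o$ and the support of $\zeta$, ample enough that $\End(P_0)$ injects into $\End(P_0|_C)$. With $L$ as above, put $A_t = L(\zeta + t \cdot o)$.

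For $t \gg 0$, a general map $f : P_0 \rightarrow A_t$ is surjective, because $r \geq 2$. Its kernel $P_t$ is locally free, and $\ch(P_t) \in R(S)$. For each nonzero $\psi \in \End(P_0)$, the condition $f\psi = 0$ has codimension greater than $\dim \End(P_0)$, once $t$ is so large that the values of $f$ at any $\dim \End(P_0)+1$ points can be prescribed. So we may assume that $f\psi \neq 0$ for all $\psi \neq 0$.

We claim that $P_t$ is simple. An endomorphism $\psi$ of $P_t$ is a rational endomorphism of $P_0$ with at most a simple pole along $C$. Its polar part factors through a map $A_t \rightarrow P_0(C)|_C$, which is zero for $t \gg 0$. So $\psi \in \End(P_0)$, and it acts on $A_t$ by a scalar $a$. Then $f(\psi - a) = 0$, hence $\psi = a$.

Suppose that all this holds for $t \geq t_0$, and put $P = P_t(-m)$ with $m \gg 0$. Then $\mu_{\max}(P) < \mu(v)$. Since $P_0(-m)$ embeds in $E$, the vector $v-w = \beta + \chi c$ belongs to a one-dimensional sheaf, so it is integral. We have $\beta = C + rmh$, and $\chi$ increases by one with $t$. So coprimality holds for some $t$ with $t_0 \leq t < t_0 + \beta \cdot h$. For this choice, $\la v,w \ra = -r^2m^2h^2/2 + O(m)$, which is negative.
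\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wick}]
Ranks one and zero are Propositions \ref{prop:hilb} and \ref{prop:twist}. For a nonempty moduli space of rank at least two, choose $P$ as in Lemma \ref{lem:bundle} and put $v' = v-w$. Note that $\la w,w \ra + 2 = \dim \Ext^1(P,P)$ is even and nonnegative.

Define stability for $v'$ using a twisted bundle with $c_1 = 0$. To obtain one, take a suitable direct sum of copies of $G$ and tensor one summand with a line bundle. Since one-dimensional sheaves have integral Mukai vectors, the coprimality in Lemma \ref{lem:bundle} excludes strictly semistable sheaves of class $v'$. Proposition \ref{prop:compare}, Proposition \ref{prop:twist} and Lemma \ref{lem:reflection} now give:
$$
\int_{M(v)} \sR D = \int_{M(v')} \sR' D = W_{v'}(\sR' D) = W_v(\sR D)
$$
Since $\la v,w \ra < 0$, every invariant has the form $\sR D$ by \eqref{eqn:onto}.
\end{proof}

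\begin{thebibliography}{BFMS}

\bibitem[A]{A} N. Addington, \emph{On two rationality conjectures for cubic fourfolds}, Math. Res. Lett. 23 (2016).

\bibitem[BFMS]{BFMS} I. Barros, L. Flapan, A. Marian, R. Silversmith, \emph{On product identities and the Chow rings of holomorphic symplectic varieties}, arXiv:1912.13419.

\bibitem[B]{B} A. Beauville, \emph{On the splitting of the Bloch-Beilinson filtration}, in Algebraic cycles and motives, vol. 2, Cambridge Univ. Press, 2007.

\bibitem[BV]{BV} A. Beauville, C. Voisin, \emph{On the Chow ring of a K3 surface}, J. Algebraic Geom. 13 (2004).

\bibitem[Bu]{Bu} T.-H. B\"ulles, \emph{Motives of moduli spaces on K3 surfaces and of special cubic fourfolds}, Manuscripta Math. 161 (2020).

\bibitem[CKL]{CKL} H.-L. Chang, Y.-H. Kiem, J. Li, \emph{Torus localization and wall crossing for cosection localized virtual cycles}, Adv. Math. 308 (2017).

\bibitem[EGL]{EGL} G. Ellingsrud, L. G\"ottsche, M. Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. 10 (2001).

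\bibitem[FFZ]{FFZ} S. Floccari, L. Fu, Z. Zhang, \emph{On the motive of O'Grady's ten-dimensional hyper-K\"ahler varieties}, arXiv:1911.06572.

\bibitem[FT]{FT} L. Fu, Z. Tian, \emph{Motivic hyper-K\"ahler resolution conjecture II: Hilbert schemes of K3 surfaces}, preprint.

\bibitem[H]{H} D. Huybrechts, \emph{The K3 category of a cubic fourfold}, Compos. Math. 153 (2017).

\bibitem[KKM]{KKM} T. Kailath, S.-Y. Kung, M. Morf, \emph{Displacement ranks of matrices and linear equations}, J. Math. Anal. Appl. 68 (1979).

\bibitem[KL]{KL} Y.-H. Kiem, J. Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).

\bibitem[LL]{LL} S. Li, Z. Li, \emph{Twisted Beauville-Voisin class is Beauville-Voisin}, arXiv:2612.26214.

\bibitem[Lin]{Lin} Yijie Lin, \emph{Moduli spaces of semistable pairs on projective Deligne-Mumford stacks}, arXiv:2006.16530.

\bibitem[M1]{M1} E. Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002).

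\bibitem[M2]{M2} E. Markman, \emph{On the monodromy of moduli spaces of sheaves on K3 surfaces}, J. Algebraic Geom. 17 (2008).

\bibitem[M3]{M3} E. Markman, \emph{Lagrangian fibrations of holomorphic-symplectic varieties of $K3^{[n]}$-type}, arXiv:1301.6584.

\bibitem[MN]{MN} D. Maulik, A. Negu\c{t}, \emph{Lehn's formula in Chow and conjectures of Beauville and Voisin}, arXiv:1904.05262.

\bibitem[MPT]{MPT} D. Maulik, R. Pandharipande, R. P. Thomas, \emph{Curves on K3 surfaces and modular forms}, J. Topol. 3 (2010).

\bibitem[MSY]{MSY} D. Maulik, J. Shen, Q. Yin, \emph{On the Orlov conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, arXiv:2601.20289.

\bibitem[Mo]{Mo} T. Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. 1972, Springer, 2009.

\bibitem[Ne]{Ne} N. Nekrasov, \emph{BPS/CFT correspondence: non-perturbative Dyson-Schwinger equations and $qq$-characters}, J. High Energy Phys. (2016).

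\bibitem[Ni]{Ni} F. Nironi, \emph{Moduli spaces of semistable sheaves on projective Deligne-Mumford stacks}, arXiv:0811.1949.

\bibitem[O1]{O1} G. Oberdieck, \emph{A Lie algebra action on the Chow ring of the Hilbert scheme of points of a K3 surface}, Comment. Math. Helv. 96 (2021).

\bibitem[O2]{O2} G. Oberdieck, \emph{Universality of descendent integrals over moduli spaces of stable sheaves on K3 surfaces}, SIGMA 18 (2022), 076.

\bibitem[Pe]{Pe} C. Pedrini, \emph{On the finite dimensionality of a K3 surface}, Manuscripta Math. 138 (2012).

\bibitem[Pr]{Pr} Y. Prieto-Monta\~nez, \emph{On hyperk\"ahler manifolds of $K3^{[n]}$-type with large Picard number}, arXiv:2408.16610.

\bibitem[R1]{R1} U. Rie\ss, \emph{On the Chow ring of birational irreducible symplectic varieties}, Manuscripta Math. 145 (2014).

\bibitem[R2]{R2} U. Rie\ss, \emph{On the Beauville conjecture}, arXiv:1409.3484.

\bibitem[Si]{Si} B. Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in Frobenius manifolds, Vieweg, 2004.

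\bibitem[T]{T} M. Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996).

\bibitem[TV]{TV} B. To\"en, M. Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).

\bibitem[V]{V} C. Voisin, \emph{On the Chow ring of certain algebraic hyper-K\"ahler manifolds}, Pure Appl. Math. Q. 4 (2008).

\bibitem[Wa]{Wa} M. Wandel, \emph{Moduli spaces of semistable pairs in Donaldson-Thomas theory}, Manuscripta Math. 147 (2015).

\bibitem[Y]{Y} Q. Yin, \emph{Finite-dimensionality and cycles on powers of K3 surfaces}, Comment. Math. Helv. 90 (2015).

\bibitem[Yo]{Yo} K. Yoshioka, \emph{Moduli spaces of twisted sheaves on a projective variety}, Adv. Stud. Pure Math. 45 (2006).

\end{thebibliography}

\end{document}
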